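\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}

\title[Gromov width and uniruling]{Gromov width and uniruling for Lagrangians without even rational homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
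We prove the uniruling conjecture of Barraud--Cornea for closed orientable aspherical Lagrangians of any dimension, in every tame symplectic manifold. Consequently their Gromov width is at most twice their displacement energy, and the factor two is optimal. Under a mild spin condition, asphericity can be weakened to the vanishing of the even rational homotopy groups. The proof solves a Maurer--Cartan equation with coefficients in the cohomology of the based loop space.
\end{abstract}

\maketitle

\section{Introduction}

Charette \cite{Cha15} proved that the Gromov width of a Lagrangian $2$--torus in a tame symplectic manifold is at most twice its displacement energy. His argument rests on an index computation which is special to surfaces. In this paper we obtain the same inequality in every dimension, again with no assumption of monotonicity and none on the ambient manifold beyond tameness. Some hypothesis on the topology of the Lagrangian is unavoidable, since Dimitroglou Rizell \cite{DR} found closed Lagrangians of infinite width in $\C^n$.

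Let $L\subset (M^{2n},\omega)$ be a closed connected Lagrangian. Following Barraud--Cornea \cite{BC06,BC07}, its relative Gromov width $w_G(L)$ is the supremum of $\pi r^2$ over all symplectic embeddings $e\colon B^{2n}(r)\to M$ with $e^{-1}(L)=B^{2n}(r)\cap\R^n$. Its displacement energy $E(L)\in[0,\infty]$ is the infimum of
$$\|H\|:=\int_0^1\big(\max_M H_t-\min_M H_t\big)\,dt$$
over the compactly supported Hamiltonians whose time one map displaces $L$.

We say that $L$ \emph{satisfies} $(*)$ if
\begin{itemize}
\item $L$ is orientable;
\item $\pi_{2k}(L)\otimes\Q=0$ for every $k\geq 1$;
\item the universal cover of $L$ is spin, or $L$ is relatively spin in $M$.
\end{itemize}
The last condition is automatic when $\pi_2(L)=0$. Thus $(*)$ holds for all orientable aspherical manifolds, spin or not. It also holds for compact Lie groups, for orientable $3$--manifolds with $\pi_2=0$, for spheres of odd dimension, and for products of all these. Our main result is the following.

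\begin{mainthm}\label{thm:main}
Let $L$ be a closed connected Lagrangian in a tame symplectic manifold. If $L$ is orientable and aspherical, or more generally if it satisfies $(*)$, then
$$w_G(L)\leq 2E(L).$$
In particular this holds for every Lagrangian torus.
\end{mainthm}

We deduce it from Theorem \ref{thm:uniruling}, which does not require $L$ to be displaceable. That theorem proves the conjecture of Barraud--Cornea \cite[Conjecture 3.15]{BC06} for Lagrangians satisfying $(*)$, in the form used in \cite{Cha15}, where spheres are allowed among the uniruling curves.

For monotone Lagrangians these questions were settled by Biran--Cornea \cite{BiC} and Charette \cite{Cha12}. Without monotonicity, the known bounds in higher dimensions require an exact ambient manifold. Borman--McLean \cite{BM} proved $w_G(L)\leq 4E(L)$ for orientable Lagrangians of non-positive curvature in Liouville manifolds. Faisal--Li \cite[Corollary 16]{FL} recently obtained the bound $4E(L)$ for oriented spin aspherical Lagrangians in Liouville domains with $c_1=0$. They also bound the width by Gutt--Hutchings capacities, which we do not consider. Their method comes from the programme of Fukaya \cite{Fuk} on aspherical Lagrangians, carried out in $\C^n$ by Irie \cite{Irie}. Closest in spirit to our argument is the work of S.~Li \cite{Li1,Li2}, who uses based loops to study closed spin Lagrangians in $\C^n$ and obtains results of uniruling type for them. Compared with the displacement energy bounds of \cite{BM,FL}, Theorem \ref{thm:main} has the optimal constant, holds in all tame manifolds, closed ones included, and applies to a larger class of Lagrangians.

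The next proposition is the heart of the proof. It says that a holomorphic disc which is alone through one point forces discs through all points. Let $Z$ be a closed connected Lagrangian in a tame symplectic manifold $W$, with an almost complex structure as in \S\ref{sec:prelim}. Write $\Mm_1(\beta)$ for the space of stable discs in the class $\beta\in H_2(W,Z)$ with one boundary marked point, and $\ev_0\colon\Mm_1(\beta)\to Z$ for the evaluation map. Let $\Pi\subset H_2(W,Z)$ be the monoid generated by the classes of stable discs. For $\sigma\in\Pi$, put
$$S(\sigma):=\{\beta\in\Pi\setminus\{0\}\mid \sigma-\beta\in\Pi\},\qquad \Mm_{\leq\sigma}:=\coprod_{\beta\in S(\sigma)}\Mm_1(\beta).$$

\begin{prop}\label{prop:main}
Assume that $Z$ satisfies $(*)$ and $\dim Z\geq 3$. Suppose that some $y_0\in Z$ has exactly one preimage under $\ev_0\colon\Mm_{\leq\sigma}\to Z$. Suppose also that this preimage is a smooth Fredholm regular disc in the class $\sigma$, at which $\ev_0$ is a local diffeomorphism. Then $\ev_0\colon\Mm_{\leq\sigma}\to Z$ is surjective.
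\end{prop}

The idea is as follows. We twist the curved $A_\infty$ algebra of $Z$ by coefficients chosen so that every obstruction to the Maurer--Cartan equation can be read off at a single point. If no disc passes through some point, the equation can be solved, and the disc through $y_0$ then gives a contradiction. This is done in \S\ref{sec:structures}. In \S\ref{sec:proof} we apply the proposition to $Z=S^1\times S^1\times L$.

The $A_\infty$ algebra and its obstruction theory are due to Fukaya--Oh--Ohta--Ono \cite{FOOO09}. Unlike \cite{Cha15}, we rely on their theory of Kuranishi structures; what we need from it is stated in \S\ref{sec:prelim}. Coefficients in the based loop space and in the group ring go back to Barraud--Cornea \cite{BC07} and Damian \cite{Dam}. For the twisting by $w_2$, compare Rezchikov \cite{Rez}. In \S\ref{sec:proof} we use the graph construction of Gromov \cite{Gro} and the energy estimate of Chekanov \cite{Che} and Oh \cite{Oh}.

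\begin{rem}\label{rem:sharp}
The constant is optimal in every dimension. Let $N$ be a closed orientable aspherical manifold, for instance $T^{n-1}$. Let $L\subset\C\times T^*N$ be the product of a circle enclosing area $A$ with the zero section, so that $E(L)\leq A$. If $\pi r^2<2A$, then $B^2(r)$ embeds in $\C$ relative to the circle. Also $B^{2n-2}(r)$ embeds in $T^*N$ relative to $N$, by a rescaling $(x,y)\mapsto(\epsilon x,y/\epsilon)$ in a chart. Hence $w_G(L)\geq 2A$, and equality holds in Theorem \ref{thm:main}.

The condition on $\pi_{2k}$ cannot be dropped for any single $k\geq1$. Indeed, the embeddings of $S^1\times S^{2k}$ in $\C^{2k+1}$ constructed in \cite{EEMS} have infinite width \cite{DR}. These manifolds are spin, and $\pi_{2k}$ is their only even homotopy group which is not torsion. Orientability is needed already for surfaces, see \cite{DR} and \cite[\S1]{Cha15}. We do not know whether the third condition in $(*)$ is necessary when $\pi_2(L)$ is a non-zero torsion group.
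\end{rem}

\section{Twisted operations and the proof of Proposition \ref{prop:main}}\label{sec:structures}

\subsection{Preliminaries}\label{sec:prelim}

A symplectic manifold is \emph{tame} if it has a compatible almost complex structure which is tame at infinity in the sense of \cite[Definition 4.1.1]{Sik}. Closed manifolds are tame. We write $\Jj(M)$ for the set of such structures on $M$.

In this section $(W,\omega_W)$ is tame and $Z\subset W$ is a closed connected oriented Lagrangian with $\dim Z\geq3$. We fix an almost complex structure which is tamed by $\omega_W$ and agrees with an element of $\Jj(W)$ outside a compact set. No genericity is assumed. The Maslov index $\mu\colon H_2(W,Z)\to\mathbb Z$ is \emph{even}, because $Z$ is oriented.

Let $\Mm_{k+1}(\beta)$ be the compact space of stable discs in the class $\beta$ with cyclically ordered boundary marked points $z_0,\dots,z_k$. Sphere components are allowed. The evaluation maps are $\ev_0,\dots,\ev_k$. We quote the following from \cite[Theorems 2.5 and 2.16]{FOOO24} and \cite[Theorem 21.35 and Chapter 22]{FOOO20}.

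\begin{thm}[Fukaya--Oh--Ohta--Ono]\label{thm:fooo}
Assume that $Z$ is relatively spin, and fix finitely many pairs $(k,\beta)$. The following statements hold for these pairs and for those which occur in their boundaries.
\begin{enumerate}
\item $\Mm_{k+1}(\beta)$ has an oriented Kuranishi structure with corners, of dimension $\dim Z+\mu(\beta)+k-2$, and the evaluation maps are smooth. Up to explicit signs, its normalized boundary is the disjoint union of the fibre products
$$\Mm_{k_1+1}(\beta_1)\,{}_{\ev_i}\!\times_{\ev_0}\Mm_{k_2+1}(\beta_2),\qquad k_1+k_2=k+1,\quad\beta_1+\beta_2=\beta,\quad 1\leq i\leq k_1 .$$
\item After thickening these structures and attaching outer collars, which does not change the images of the evaluation maps, there are CF--perturbations which make $\ev_0$ strongly submersive and restrict to the fibre product perturbations on the boundary. For each small value of the perturbation parameter $\epsilon$, they define an integration along the fibres $(\ev_0)_!$.
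\item Define operations of degree $2-k-\mu(\beta)$ on the differential forms of $Z$ by $\mm_{1,0}=d$ and otherwise by
$$\mm_{k,\beta}(\alpha_1,\dots,\alpha_k)=\pm(\ev_0)_!\big(\ev_1^*\alpha_1\wedge\dots\wedge\ev_k^*\alpha_k\big).$$
Then $\mm_{2,0}(\alpha_1,\alpha_2)=(-1)^{|\alpha_1|}\alpha_1\wedge\alpha_2$, we have $\mm_{k,0}=0$ for $k\neq1,2$, and
\begin{equation}\label{eq:ainfty}
\sum_{\substack{k_1+k_2=k+1\\ \beta_1+\beta_2=\beta}}\ \sum_{i=1}^{k_1}(-1)^{\sum_{j<i}(|\alpha_j|-1)}\,\mm_{k_1,\beta_1}\big(\alpha_1,\dots,\mm_{k_2,\beta_2}(\alpha_i,\dots,\alpha_{i+k_2-1}),\dots,\alpha_k\big)=0.
\end{equation}
\end{enumerate}
\end{thm}

We have normalized the signs of $\mm_{1,0}$ and $\mm_{2,0}$; the other conventions in use differ by signs depending only on degrees. Relation \eqref{eq:ainfty} is Stokes' formula for $(\ev_0)_!$, with the boundary terms rewritten by the composition formula for fibre products. Both formulas hold for arbitrary forms on the Kuranishi spaces \cite[Chapters 8--10]{FOOO20}. See also \cite{Ono} for the signs.

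By definition of a CF--perturbation, the perturbed Kuranishi maps converge in $C^1$ to the unperturbed ones as $\epsilon\to0$. This has two consequences for a fixed $y\in Z$ and small $\epsilon$.
\begin{itemize}
\item[(L1)] If $y\notin\ev_0(\Mm_{k+1}(\beta))$, then $(\ev_0)_!h$ vanishes at $y$ for every form $h$.
\item[(L2)] Suppose that the fibre of $\ev_0\colon\Mm_1(\beta)\to Z$ over $y$ is one smooth regular disc, at which $\ev_0$ is a local diffeomorphism. If the function $h$ equals a constant $c$ near this disc, then $((\ev_0)_!h)(y)=\pm c$.
\end{itemize}
Indeed, in (L1) the perturbed zero sets miss the fibre over $y$. In (L2) there is no isotropy, each perturbed zero set meets the fibre in one transverse point, and the average over the family of perturbations has total mass one. We shall use these facts at two points only, so one value of $\epsilon$ suffices.

The relative spin structure in Theorem \ref{thm:fooo} serves only to orient the moduli spaces. The Kuranishi structures and their perturbations are constructed without it. We recall how orientations arise \cite[\S\S8.1 and 8.3]{FOOO09}; see also \cite[Lemma 11.7]{Sei}. Let $\Fr\to Z$ be the oriented frame bundle. The boundary loop of a stable disc lifts to a loop in $\Fr$, and there are two homotopy classes of such lifts.
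\begin{itemize}
\item[(O1)] Each lift orients the moduli space near the given disc, and the two classes of lifts give opposite orientations.
\item[(O2)] At a boundary point of the moduli space, lift the boundary loops of the two factors so that they agree at the node, and lift the total boundary loop by concatenation. Then the three orientations are related by the signs of Theorem \ref{thm:fooo}(1).
\end{itemize}
A spin structure on $Z$ selects one class of lifts for each disc. When there is none, we will compensate for the ambiguity in (O1) by the choice of coefficients.

\subsection{The coefficients}\label{sec:coeff}

From now on $Z$ satisfies $(*)$, and $X$ is its universal cover. If $X$ is spin, set $G:=\pi_1(\Fr)$. This group is a central extension of $\pi_1(Z)$ by a group $\{1,\varepsilon\}$ of order two, and it acts on $X$ through $\pi_1(Z)$. A \emph{module} will mean a real representation of $G$, of any dimension, on which $\varepsilon$ acts as $-1$. A superscript $-$ denotes the $(-1)$--eigenspace of $\varepsilon$.

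If instead $Z$ is relatively spin, we use the orientations of Theorem \ref{thm:fooo}. In that case one should replace $\Fr$ by $Z$ and $G$ by $\pi_1(Z)$ below, and ignore everything which involves $\varepsilon$.

For a vector space $V$, let $\Omega_X\otimes V$ be the sheaf of forms with values locally in a finite dimensional subspace of $V$, and let $\Omega(X;V)$ be its space of sections. Let $V=\bigoplus_{j\geq0}V^j$ be a graded module with $V^j=0$ for odd $j$. We grade $\Omega(X;V)$ by total degree and set
$$\Aa^m:=\{G\text{--equivariant linear maps }V\to\Omega(X;V)\text{ of degree }m\}.$$
Such a map extends to an $\Omega_X$--linear endomorphism of $\Omega_X\otimes V$, so $\Aa$ is a differential graded algebra under composition. Its elements are forms on $Z$ with values in the endomorphisms of $V$.

Each $a\in\Aa^m$ is a sum of components of form degree between $0$ and $\dim Z$, and \emph{these form degrees have the parity of $m$}. We write $a^{[0]}$ for the component of form degree zero. By equivariance, it makes sense to say that $a^{[0]}$ vanishes at a point of $Z$. For $\theta\in\Aa^1$ we put $d_\theta a:=da+\theta a-(-1)^{|a|}a\theta$.

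\begin{lem}\label{lem:coeff}
There are a non-zero graded module $V$ as above and an element $\theta\in\Aa^1$ such that:
\begin{enumerate}
\item $d\theta+\theta^2=0$, and all components of $\theta$ have form degree at least $3$;
\item if $a\in\Aa$ has even degree, $d_\theta a=0$, and $a^{[0]}$ vanishes at one point of $Z$, then $a$ is $d_\theta$--exact.
\end{enumerate}
\end{lem}

\begin{proof}
The aspherical case is immediate. Take $V=V^0=\R[G]^-$ and $\theta=0$. Evaluation on the generator of $V$ identifies the complex $\Aa$ with $\Omega(X;V)$, whose cohomology consists of the constant functions because $X$ is contractible.

In general we construct a model of the path fibration, in the manner of Hirsch \cite{Hir}. No finiteness of the homology of $X$ is assumed.

\emph{Step 1: injective modules.} Let $\mathcal S$ be a $G$--equivariant sheaf of $C^\infty_X$--modules on which $\varepsilon$ acts as $-1$. We claim that $\Gamma(\mathcal S)$ is an injective module. Choose $\chi\in C^\infty_c(X)$ with $\sum_{g\in G}g\chi=1$. Given modules $N'\subset N$ and an equivariant map $N'\to\Gamma(\mathcal S)$, let $f$ be any linear extension to $N$. The locally finite sum
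$$v\mapsto\sum_{g\in G}(g\chi)\cdot gf(g^{-1}v)$$
is then an equivariant extension.

\emph{Step 2: the path fibration.} Let $P$ be the space of paths in $X$ starting at a base point, and define $q\colon G\times P\to X$ by $q(g,\gamma)=g\gamma(1)$. This is an equivariant fibration. Its fibre is a disjoint union of copies of the based loop space of $X$, up to homotopy. That loop space is connected, and by $(*)$ its rational homotopy lies in even degrees. Its rational homology is the enveloping algebra of its rational homotopy \cite[Appendix]{MM}. So the real cohomology of the fibre lies in even degrees.

Let $\mathcal G$ be the Godement resolution of the constant sheaf $\R$ on $G\times P$, and put
$$\Kk:=\Omega_X\otimes_\R(q_*\mathcal G)^-.$$
This is an equivariant sheaf of differential graded $\Omega_X$--modules, quasi-isomorphic to $(q_*\mathcal G)^-$ by the Poincar\'e lemma. The cohomology sheaf $\Hh^j(\Kk)$ is locally constant, with stalk $H^j(\text{fibre})^-$. It is therefore constant, and we let $V^j$ be its module of sections. Then $V^0\neq0$, and $V^j=0$ for odd $j$.

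Both $\Kk$ and $(q_*\mathcal G)^-$ are bounded below complexes of acyclic sheaves. Hence $H^*(\Gamma\Kk)=H^*(G\times P)^-$. As $P$ is contractible, this is concentrated in degree zero, where it is the module $I$ of real functions on $G$ which are odd under $\varepsilon$. The module $I$ is injective, since $\Hom_G(N,I)$ is the linear dual of $N$.

\emph{Step 3: construction of $\theta$.} We define inductively an equivariant differential $d+\theta$ on $\Ee_i:=\Omega_X\otimes V^{<i}$, with $\theta(V^j)\subset\Omega(X;V^{<j})$. At the same time we define an equivariant $\Omega_X$--linear chain map $f\colon\Ee_i\to\Kk$ which is an isomorphism on $\Hh^j$ for $j<i$. Filter $\Ee_i$ by the degree in $V$. Since $V$ is even, we find that $\Hh^j(\Ee_i)$ is the constant sheaf $V^j$ for $j<i$ and is zero for $j\geq i$.

We start from $\Ee_0=0$, and there is nothing to do for odd $i$. Let $i$ be even, and let $\Cc$ be the cone of $f\colon\Ee_i\to\Kk$. Then $\Hh^j(\Cc)=0$ for $j<i$ and $\Hh^i(\Cc)=V^i$. So $\Gamma\Cc$ is a bounded below complex which is exact in degrees less than $i$ and has $H^i=V^i$. Its terms are injective by Step 1. By induction on the degree, its module of coboundaries in degree $i$ is injective too. The projection from cocycles to $V^i$ therefore has an equivariant section $v\mapsto(\kappa(v),\eta(v))$, where
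$$\kappa(v)\in\Gamma\Kk^i,\qquad\eta(v)\in\Gamma\Ee_i^{i+1},\qquad(d+\theta)\eta(v)=0,\qquad d\kappa(v)=f(\eta(v)).$$
For $v\in V^i$, set $\theta(v):=\eta(v)$ and $f(v):=\kappa(v)$. This extends the differential and the chain map to $\Ee_{i+1}$. Locally $\eta(v)=(d+\theta)c$ for a section $c$ of $\Ee_i$. The cocycle $v-c$ then represents $v$ in $\Hh^i(\Ee_{i+1})$, and its image $\kappa(v)-f(c)$ represents $v$ in $\Hh^i(\Kk)$. This completes the induction.

The element $\eta(v)$ has total degree $i+1$ and takes values in $V^{\leq i-2}$, so its form degrees are at least $3$. This proves (1).

\emph{Step 4: proof of (2).} In the limit, $f$ is a quasi-isomorphism of complexes of fine sheaves. Thus $(\Omega(X;V),d+\theta)$ is an injective resolution of the injective module $I$. It follows that $\Hom_G(N,\Omega(X;V))$ is exact in positive degrees for every module $N$. In degree zero, its cocycles take values in the constant functions $X\to V^0$.

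Let $a\in\Aa^m$ be as in (2), and suppose that $a$ vanishes on $V^{<i}$. Since $\theta(V^i)\subset\Omega(X;V^{<i})$, the restriction of $a$ to $V^i$ is a cocycle of degree $i+m$ in $\Hom_G(V^i,\Omega(X;V))$. If $i+m<0$, it is zero. If $i+m=0$, it is constant and vanishes at a point, so it is again zero. If $i+m>0$, it equals $(d+\theta)\circ c_i$ for some equivariant $c_i$, which we extend by zero on the other $V^j$.

The cocycle $a-d_\theta c_i$ vanishes on $V^{\leq i}$. It has the same component of form degree zero as $a$, because $c_i$ is odd. We may therefore continue with $i+1$. The sum $c=\sum_ic_i$ is an element of $\Aa^{m-1}$, and $a=d_\theta c$.
\end{proof}

\subsection{The operations with coefficients}\label{sec:twisted}

Regard $V$ as a local system on $\Fr$. Take a stable disc in $\Mm_{k+1}(\beta)$ and lift its boundary loop to $\Fr$. For $0\leq i\leq k$, let $g_i$ be the parallel transport backwards along the arc from $z_i$ to $z_{i+1}$, where $z_{k+1}=z_0$. For $a_1,\dots,a_k\in\Aa$, set $\mm_{1,0}=d$ and otherwise
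\begin{equation}\label{eq:twisted}
\mm_{k,\beta}(a_1,\dots,a_k):=\pm(\ev_0)_!\big(g_0\circ\ev_1^*a_1\circ g_1\circ\dots\circ\ev_k^*a_k\circ g_k\big).
\end{equation}
The sign is that of Theorem \ref{thm:fooo}(3), and the orientation is the one given by the lift.

\begin{lem}\label{lem:twisted}
Formula \eqref{eq:twisted} defines operations of degree $2-k-\mu(\beta)$ on $\Aa$. They also change the total form degree of their inputs by $2-k-\mu(\beta)$. They satisfy \eqref{eq:ainfty}, with $\mm_{2,0}(a_1,a_2)=(-1)^{|a_1|}a_1a_2$ and $\mm_{k,0}=0$ for $k\neq1,2$.
\end{lem}

\begin{proof}
Changing the class of the lift multiplies the integrand by $\varepsilon=-1$. By (O1) it also reverses the orientation. So \eqref{eq:twisted} does not depend on the lift.

We now reduce \eqref{eq:twisted} to scalar integrals. The homotopy classes of the $k+1$ boundary arcs define a continuous lift of $(\ev_0,\dots,\ev_k)$ to a covering space of $Z^{k+1}$. This lift extends to the collars. It also extends uniquely to the Kuranishi neighbourhoods, once these are so small that they are mapped into products of convex balls.

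Cover $Z$ by finitely many balls $U_\nu$, each with a section of $\Fr$ and a trivialization of $V$ along it. The part of the moduli space where $\ev_i\in U_{\nu_i}$ for all $i$ splits into disjoint open pieces according to the classes of the arcs. On one piece we may choose the lifts of the arcs so that every $g_i$ is a constant element of $G$, and this choice orients the piece. Suppose that $a_i=\alpha_i\otimes A_i$, where $\alpha_i$ is a scalar form with compact support in $U_{\nu_i}$ and $A_i$ is a constant endomorphism. Then the contribution of the piece over $U_{\nu_0}$ is
$$\pm(\ev_0)_!\big(\ev_1^*\alpha_1\wedge\dots\wedge\ev_k^*\alpha_k\,|_{\text{piece}}\big)\otimes g_0A_1g_1\cdots A_kg_k .$$
General inputs are treated with a partition of unity. Fix a vector of $V$ and a compact subset of $U_{\nu_0}$. By compactness only finitely many pieces contribute. Each $a_i$ is then evaluated on a finite dimensional subspace of $V$, where it is a finite sum of terms $\alpha_i\otimes A_i$. So the operations are well defined. Their degrees are as stated, because the $g_i$ preserve the grading of $V$.

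Consider a boundary face $\Mm_{k_1+1}(\beta_1)\,{}_{\ev_i}\!\times_{\ev_0}\Mm_{k_2+1}(\beta_2)$, with lifts chosen as in (O2). The arcs of the nodal disc which pass through the node are concatenations of arcs of the two factors. Hence the integrand on this face is the integrand of the first factor, with the integrand of the second factor inserted in the $i$th place. By (O2), the face carries the same sign as in the scalar case. The transports commute with $d$, and they cause no Koszul signs since $V$ is even. Apply Stokes' formula and the composition formula to the scalar integrals above, with a partition of unity at the node. They give \eqref{eq:ainfty} term by term, as in Theorem \ref{thm:fooo}(3).

For $\beta=0$ the boundary loops are constant and we may take all $g_i=1$. This gives the last assertions.
\end{proof}

Properties (L1) and (L2) apply to each of the scalar integrals. In particular, in the situation of (L2), the value of $\mm_{0,\beta}$ at $y$ is given, up to sign, by the action on $V$ of an element of $G$.

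\subsection{The Maurer--Cartan equation}\label{sec:mc}

We can now prove Proposition \ref{prop:main}. Write $S:=S(\sigma)$. By Gromov compactness $S$ is finite, and the areas of the non-zero elements of $\Pi$ have a positive lower bound. If an element of $S$ is written as a sum of elements of $\Pi$, then all the terms lie in $S\cup\{0\}$.

Take $V$ and $\theta$ from Lemma \ref{lem:coeff}, and put $b_0:=-\theta$. Given elements $b_\beta\in\Aa^{1-\mu(\beta)}$ for $\beta\in S$, define
\begin{equation}\label{eq:curv}
F_\beta:=\sum_{k\geq0}\ \sum_{\beta_0+\dots+\beta_k=\beta}\mm_{k,\beta_0}(b_{\beta_1},\dots,b_{\beta_k})\in\Aa^{2-\mu(\beta)},\qquad\beta\in S\cup\{0\},
\end{equation}
where all $\beta_j$ lie in $S\cup\{0\}$. Since $\mu$ is even, every $b_\beta$ is odd and every $F_\beta$ is even.

The sum is finite. Indeed, the number of non-zero $\beta_j$ is bounded by area. If $r$ of the inputs equal $b_0$, the term has form degree at least $2r+2-\mu(\beta_0)$ by Lemma \ref{lem:coeff}(1), so it vanishes for large $r$. For the same reason, all terms of \eqref{eq:ainfty} with these inputs vanish when $k$ is large. The bounds depend only on $S$ and $\dim Z$. So we need Theorem \ref{thm:fooo} only for finitely many pairs $(k,\beta)$, which can be fixed in advance.

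We have $F_0=-d\theta-\theta^2=0$. For every $a\in\Aa$,
$$\mm_{1,0}(a)+\mm_{2,0}(b_0,a)+\mm_{2,0}(a,b_0)=d_\theta a .$$
Therefore, for $\beta\in S$,
\begin{equation}\label{eq:split}
F_\beta=d_\theta b_\beta+(\text{terms involving only the }b_\gamma\text{ with }\omega_W(\gamma)<\omega_W(\beta)).
\end{equation}

The key observation concerns $F_\beta^{[0]}$. The terms of \eqref{eq:curv} with $\beta_0=0$ are differentials or products of odd forms, so they do not contribute to it. For $\beta_0\neq0$, forgetting marked points shows that $\ev_0(\Mm_{k+1}(\beta_0))\subset\ev_0(\Mm_1(\beta_0))$. By (L1) we conclude:
\begin{equation}\label{eq:key}
\text{only the terms with $\beta_0\in S$ and $y\in\ev_0(\Mm_1(\beta_0))$ contribute to $F_\beta^{[0]}$ at $y$.}
\end{equation}

Assume, for a contradiction, that some $y_1\in Z$ is not in the image of $\Mm_{\leq\sigma}$. We choose the $b_\beta$ in order of increasing area so that $F_\beta=0$. Suppose that this has been done for the classes of area less than $\omega_W(\beta)$, and set provisionally $b_\beta=0$. Sum the relations \eqref{eq:ainfty} over all strings of inputs $b_\gamma$ with total class $\beta$. The inputs are odd, so there are no signs, and we obtain
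$$\sum\mm_{k,\beta_0}(b_{\beta_1},\dots,b_{\beta_{i-1}},F_{\beta_i},b_{\beta_{i+1}},\dots,b_{\beta_k})=0 .$$
Here the sum is over $1\leq i\leq k$ and $\beta_0+\dots+\beta_k=\beta$. By induction, the terms with $\beta_i\neq\beta$ vanish. What remains is $d_\theta F_\beta=0$. By \eqref{eq:key}, $F_\beta^{[0]}$ vanishes at $y_1$. Lemma \ref{lem:coeff}(2) gives $F_\beta=d_\theta c$ with $c\in\Aa^{1-\mu(\beta)}$. By \eqref{eq:split}, the choice $b_\beta:=-c$ makes $F_\beta$ vanish.

In particular we reach $F_\sigma=0$. Now evaluate $F_\sigma^{[0]}$ at $y_0$. By \eqref{eq:key} and the hypothesis on $y_0$, only the terms $\mm_{k,\sigma}(b_0,\dots,b_0)$ can contribute. We have $\mu(\sigma)=2$, since $\ev_0$ is a local diffeomorphism at a regular disc in this class. So the $k$th term has form degree at least $2k$, and only $\mm_{0,\sigma}$ remains. By (L2), its value at $y_0$ is an invertible endomorphism of $V\neq0$. This contradicts $F_\sigma=0$ and proves Proposition \ref{prop:main}. \qed

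\section{A uniruling theorem and the proof of Theorem \ref{thm:main}}\label{sec:proof}

The Hamiltonian vector field of a compactly supported $H\colon[0,1]\times M\to\R$ is defined by $\omega(X_{H_t},\cdot)=-dH_t$, and $\phi_t$ denotes its flow.

\begin{thm}\label{thm:uniruling}
Let $L$ be a closed connected Lagrangian satisfying $(*)$ in a tame symplectic manifold $M$. Let $H$ be a compactly supported Hamiltonian and $L':=\phi_1^{-1}(L)$. For every $J\in\Jj(M)$ and every $p\in L\setminus L'$, there is a non-constant $J$--holomorphic curve through $p$ of area at most $\|H\|$. It is a sphere, a disc with boundary on $L$, or a strip $v\colon\R\times[0,1]\to M$ with relatively compact image, $v(\R\times\{0\})\subset L$ and $v(\R\times\{1\})\subset L'$.
\end{thm}

\begin{proof}
Assume that no such sphere or disc exists. We will produce a strip. After reparametrizing time, we may suppose that $H_t=0$ for $t$ near $0$ and $1$, and we extend $H$ by zero to all $t\in\R$.

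\emph{Step 1: an auxiliary Lagrangian.} Let $D\subset\C$ be the closed unit disc. Identify $D\setminus\{\pm1\}$ conformally with $\R\times[0,1]$, with coordinates $(s,t)$, and let $z_*\in\partial D$ correspond to $(0,0)$.

Fix $R>0$. Choose a compactly supported function $\rho\colon\R\to[0,1]$ which equals $1$ on $[-R,R]$ and is monotone on either side. The $1$--form $Y:=\rho(s)X_{H_t}\otimes dt$ is supported in the interior of $D$, and we extend it by zero to $\C$. Choose a smooth compactly supported $\tau\colon\C\to\R$ which equals $t$ on $[-R,R]\times[0,1]$, and put $J_z:=(\phi_{\tau(z)})_*J$. Note that $J_{z_*}=J$.

Let $T^2$ be a flat complex torus, $C\subset T^2$ a non-contractible embedded circle, and $w_0,w_1$ two points of $C$. Choose a smooth $\lambda\colon T^2\to[0,1]$ which vanishes near $w_0$ and has $\lambda(w_1)=1$. Set
$$W:=T^2\times\C\times M,\qquad Z:=C\times\partial D\times L,\qquad\omega_W:=\omega_{T^2}+A\,\omega_\C+\omega .$$
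The Lagrangian $Z$ satisfies $(*)$ and has dimension at least $3$. At a point $(w,z,x)$ define
$$\hat J(\zeta,\xi,v):=\big(i\zeta,\ i\xi,\ J_z(v-\lambda(w)Y(\xi))+\lambda(w)Y(i\xi)\big).$$
This almost complex structure equals $i\oplus i\oplus J$ outside a compact set. It is tamed by $\omega_W$ if the constant $A$ is large, because the terms of $\omega_W(\cdot,\hat J\cdot)$ which contain $Y$ are bounded by a constant times $|\xi||v|$.

\emph{Step 2: the discs on $Z$.} The projections of $W$ to $T^2$ and to $\C$ are holomorphic. Since $\pi_2(T^2,C)=0$, every stable disc lies over a single point $w\in C$. For $\beta\in H_2(W,Z)$, let $\delta(\beta)$ be the degree of its projection to $(\C,\partial D)$, and let $\omega(\beta)$ be the area of its projection to $M$. A stable disc has $\delta\geq0$.

If $\delta=0$, it is a stable $J_z$--holomorphic disc in a fibre $M$, so that $\omega(\beta)\geq0$.

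If $\delta=1$, one component is the graph of a map $u\colon(D,\partial D)\to(M,L)$ which solves
\begin{equation}\label{eq:floer}
\partial_su+J_z\big(\partial_tu-\lambda(w)\rho(s)X_{H_t}(u)\big)=0 .
\end{equation}
The other components, which we call bubbles, are $J_z$--holomorphic curves in fibres. Integration by parts gives
$$E(u):=\int\omega(\partial_su,J_z\partial_su)\,ds\,dt=\int u^*\omega+\lambda(w)\int\rho'(s)H_t(u)\,ds\,dt .$$
The function $\rho$ increases from $0$ to $1$ and then decreases to $0$. Hence
\begin{equation}\label{eq:energy}
E(u)+(\text{total area of the bubbles})\leq\omega(\beta)+\lambda(w)\|H\| .
\end{equation}

Thus the elements of $\Pi$ with $\delta=0$ have $\omega\geq0$, and those with $\delta=1$ have $\omega\geq-\|H\|$. Let $\sigma$ be the class of the holomorphic disc $\{w_0\}\times D\times\{p\}$, so that $\delta(\sigma)=1$ and $\omega(\sigma)=0$. Applying these bounds to $\sigma-\beta$, we see that every $\beta\in S(\sigma)$ satisfies
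\begin{equation}\label{eq:summands}
\delta(\beta)=0\ \text{ and }\ \omega(\beta)\leq\|H\|,\qquad\text{or}\qquad\delta(\beta)=1\ \text{ and }\ \omega(\beta)\leq0 .
\end{equation}

Consider an element of $\Mm_{\leq\sigma}$ with $\ev_0=(w,z_*,p)$. Some non-constant component passes through this point. If that component lay in a fibre, it would be a $J$--holomorphic sphere or disc through $p$. Its area would be at most $\|H\|$ by \eqref{eq:energy} and \eqref{eq:summands}, which we have excluded. So the stable disc has $\delta=1$, and its graph component satisfies $u(z_*)=p$.

\emph{Step 3: the point $y_0$.} Take $y_0:=(w_0,z_*,p)$. Since $\lambda(w_0)=0$, \eqref{eq:energy} and \eqref{eq:summands} show that $u$ is constant and that there are no non-constant bubbles. By stability there are no constant ones either. So the only preimage of $y_0$ in $\Mm_{\leq\sigma}$ is the disc $\{w_0\}\times D\times\{p\}$, marked at $z_*$.

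Near this disc $\hat J=i\oplus i\oplus J_z$, and the linearized operator is a direct sum of three operators. The first two are the standard operators with boundary conditions $\R$ and $T\partial D$, which are onto. The third is $\xi\mapsto d\xi+J_z(p)\circ d\xi\circ i$, acting on maps $(D,\partial D)\to(T_pM,T_pL)$. It has index $n$. Its kernel consists of the constants, because $\int\xi^*\omega_p=0$. So it is onto as well, and the disc is regular. The nearby elements of $\Mm_1(\sigma)$ are the discs $\{w\}\times D\times\{x\}$ with a marked point on the boundary. Hence $\ev_0$ is a local diffeomorphism there.

Proposition \ref{prop:main} now gives an element of $\Mm_{\leq\sigma}$ with $\ev_0=(w_1,z_*,p)$. By Step 2, its graph component is a solution $u_R$ of \eqref{eq:floer} with
$$\lambda(w)=1,\qquad u_R(0,0)=p,\qquad E(u_R)\leq\|H\| .$$

\emph{Step 4: the limit $R\to\infty$.} Outside a fixed compact set containing $L$ and the support of $H$, the maps $u_R$ are $J$--holomorphic and have area at most $\|H\|$. By the monotonicity lemma \cite[\S4]{Sik}, their images lie in a fixed compact set.

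On $[-R,R]\times[0,1]$ put $v_R(s,t):=\phi_t^{-1}(u_R(s,t))$. By the choice of $J_z$, this map is $J$--holomorphic. It has boundary on $L$ and $L'$, its area is at most $\|H\|$, and $v_R(0,0)=p$. By Gromov compactness (see \cite{Fra}), a subsequence converges on compact sets, up to bubbling, to a $J$--holomorphic strip $v$ of area at most $\|H\|$.

Either $v(0,0)=p$, or $p$ lies on a non-constant bubble of the tree attached at $(0,0)$. Such a bubble would be a sphere or a disc with boundary on $L$, of area at most $\|H\|$, and this is excluded. So $v(0,0)=p$. Finally $v$ is not constant, since $v(0,1)\in L'$ and $p\notin L'$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
We may assume that $L$ is displaceable. Let $H$ be a Hamiltonian which displaces it, so that $L\cap L'=\emptyset$. Let $e\colon B^{2n}(r)\to M$ be a symplectic embedding with $e^{-1}(L)=B^{2n}(r)\cap\R^n$, and let $r'<r$. Choose $J\in\Jj(M)$ equal to $e_*i$ on $e(B^{2n}(r'))$, and apply Theorem \ref{thm:uniruling} with $p=e(0)$.

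A strip $v$ from $L$ to $L'$ satisfies $\int_0^1|\partial_tv|^2dt\geq\operatorname{dist}(L,L')^2>0$ for every $s$, so it has infinite area. We therefore obtain a non-constant sphere or disc through $e(0)$, of area at most $\|H\|$. Its part in $e(B^{2n}(r'))$ is a proper holomorphic curve in the ball, with boundary, possibly empty, on $\R^n$. Together with its complex conjugate it forms a proper holomorphic curve without boundary through the origin, by Schwarz reflection. Lelong's inequality says that the latter has area at least $\pi r'^2$. Hence
$$\pi r'^2\leq2\|H\| .$$
It remains to let $r'\to r$, and to take the supremum over $e$ and the infimum over $H$. \qed

\begin{thebibliography}{99}

\bibitem{BC06} J.-F. Barraud, O. Cornea, \emph{Homotopic dynamics in symplectic topology}, in: Morse theoretic methods in nonlinear analysis and in symplectic topology, NATO Sci. Ser. II 217, Springer (2006), 109--148.

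\bibitem{BC07} J.-F. Barraud, O. Cornea, \emph{Lagrangian intersections and the Serre spectral sequence}, Ann. of Math. 166 (2007), 657--722.

\bibitem{BiC} P. Biran, O. Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. 13 (2009), 2881--2989.

\bibitem{BM} M. S. Borman, M. McLean, \emph{Bounding Lagrangian widths via geodesic paths}, Compos. Math. 150 (2014), 2143--2183.

\bibitem{Cha12} F. Charette, \emph{A geometric refinement of a theorem of Chekanov}, J. Symplectic Geom. 10 (2012), 475--491.

\bibitem{Cha15} F. Charette, \emph{Gromov width and uniruling for orientable Lagrangian surfaces}, Algebr. Geom. Topol. 15 (2015); arXiv:1401.1953.

\bibitem{Che} Yu. Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998), 213--226.

\bibitem{Dam} M. Damian, \emph{Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds}, Comment. Math. Helv. 87 (2012), 433--462.

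\bibitem{DR} G. Dimitroglou Rizell, \emph{Exact Lagrangian caps and non-uniruled Lagrangian submanifolds}, Ark. Mat. 53 (2015), 37--64.

\bibitem{EEMS} T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013), 1772--1803.

\bibitem{FL} S. Faisal, Y. Li, \emph{Lagrangian capacity and chain level string topology}, arXiv:2606.20051.

\bibitem{Fra} U. Frauenfelder, \emph{Gromov convergence of pseudoholomorphic disks}, J. Fixed Point Theory Appl. 3 (2008), 215--271.

\bibitem{Fuk} K. Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, in: Morse theoretic methods in nonlinear analysis and in symplectic topology, NATO Sci. Ser. II 217, Springer (2006), 231--276.

\bibitem{FOOO09} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, Parts I and II, AMS/IP Stud. Adv. Math. 46 (2009).

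\bibitem{FOOO20} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Kuranishi structures and virtual fundamental chains}, Springer Monographs in Mathematics (2020).

\bibitem{FOOO24} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Construction of Kuranishi structures on the moduli spaces of pseudo-holomorphic disks: II}, Adv. Math. 442 (2024); arXiv:1808.06106.

\bibitem{Gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{Hir} G. Hirsch, \emph{Sur les groupes d'homologie des espaces fibr\'es}, Bull. Soc. Math. Belg. 6 (1953), 79--96.

\bibitem{Irie} K. Irie, \emph{Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. 13 (2020), 870--938.

\bibitem{Li1} S. Li, \emph{The topology of Lagrangian submanifolds via open-closed string topology}, arXiv:2604.08481.

\bibitem{Li2} S. Li, \emph{Floer theory on based loops and fundamental groups of Lagrangians in $\C^n$}, arXiv:2611.06574.

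\bibitem{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem{Oh} Y.-G. Oh, \emph{Gromov--Floer theory and disjunction energy of compact Lagrangian embeddings}, Math. Res. Lett. 4 (1997), 895--905.

\bibitem{Ono} K. Ono, \emph{Sign convention for $A_\infty$-operations in Bott--Morse case}, arXiv:2504.20489.

\bibitem{Rez} S. Rezchikov, \emph{Floer homology via twisted loop spaces}, arXiv:1909.01325.

\bibitem{Sei} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society (2008).

\bibitem{Sik} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser (1994), 165--189.

\end{thebibliography}

\end{document}
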